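\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{hypo}{Hypothesis}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
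\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1.}}
\renewcommand{\d}{\mathrm{d}}

\title{From Newton's Laws to the Isothermal Euler Equations\\ in a Pipe With a Thermal Wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider classical particles at fixed positive density in a long three-dimensional pipe. They obey Newton's equations with an analytic repulsive pair potential. The only randomness in the dynamics comes from the wall, which thermalizes the transverse velocity and preserves the axial one. We prove that, in the hyperbolic scaling, density and momentum follow the isothermal Euler equations with the thermodynamic pressure, as long as the solution is smooth. In contrast with the theorem of Olla, Varadhan and Yau \cite{OVY}, no noise is added in the bulk. The main step is the ergodic hypothesis for this system: every time-averaged local limit is a mixture of Gibbs states. We obtain it by following the very fast particles emitted by the wall, which act on the rest of the fluid as test potentials.
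\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model and boundary condition}

Let $D\subset\RR^2$ be a bounded domain with outward unit normal $n$. We study $N$ particles of unit mass in the pipe $[0,L]\times\bar D$, when $N$ and $L$ grow proportionally while $D$ and the interaction stay fixed. Positions and velocities are split into axial and transverse parts,
\[ q=(x,y)\in\RR\times\bar D,\qquad p=(v,w)\in\RR\times\RR^2,\qquad z=(q,p), \]
and $\be=(1,0,0)$ denotes the direction of the axis. Away from the boundary, the motion is generated by the Hamiltonian $H=\sum_j|p_j|^2/2+\sum_{i<j}U(q_i-q_j)$:
\begin{equation}\label{eq:newton}
\dot q_j=p_j,\qquad \dot p_j=-\sum_{i\ne j}\nabla U(q_j-q_i).
\end{equation}
The two ends of the pipe reflect specularly. A particle reaching the lateral wall at $y\in\partial D$ keeps its axial velocity. Its transverse velocity is drawn anew, independently of the past, from the law
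\begin{equation}\label{eq:wall}
M_y(\d w)=(2\pi)^{-1/2}\,(w\cdot n(y))_-\,e^{-|w|^2/2}\,\d w .
\end{equation}
The lateral wall thus exchanges energy with the fluid, at temperature $1$, but neither mass nor axial momentum. On space and time scales of order $L$, the expected macroscopic law is the isothermal Euler system
\begin{equation}\label{eq:euler}
\left\{\begin{array}{ll}
\partial_t\rho+\partial_x(\rho u)=0,& x\in(0,1),\\
\partial_t(\rho u)+\partial_x\big(\rho u^2+P(\rho)\big)=0,\qquad& x\in(0,1),\\
u(t,0)=u(t,1)=0,
\end{array}\right.
\end{equation}
where $P$ is the equilibrium pressure of the interacting system.

\subsection{Physical motivations}

System \eqref{eq:euler}, usually completed by a friction term, is the basic model for gas flow in pipelines \cite{BGH}. The temperature is held constant by the wall. The law \eqref{eq:wall} is Maxwell's diffuse reflection in the cross-section, combined with perfect slip along the axis. Wall laws that accommodate each velocity component differently go back to Cercignani and Lampis \cite{CL}, and anisotropic versions are discussed in \cite{DM}. Slip is needed to observe an Euler regime: a wall absorbing a fixed fraction of the axial momentum is expected to stop the flow in a microscopic time.

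For a fixed number of particles, the ergodic properties of mechanical systems with thermal walls were studied by Goldstein, Lebowitz and Presutti \cite{GLP} and by Goldstein, Kipnis and Ianiro \cite{GKI}. A hydrodynamic limit requires information that survives as $N\to\infty$.

\subsection{Euler limits for Hamiltonian systems}

The derivation of the Euler equations from \eqref{eq:newton} at fixed density was formulated by Morrey \cite{Morrey}. The main obstacle is the ergodic hypothesis: one must show that the states produced locally by the dynamics are mixtures of Gibbs states. We refer to Spohn \cite{Spohn} and, for the present status of the problem, to Pulvirenti and Simonella \cite{PS}.

Olla, Varadhan and Yau \cite{OVY} obtained the full Euler system after adding random exchanges of momentum between particles throughout the fluid, and modifying the kinetic energy. The ergodic theory of such bulk perturbations was developed by Fritz, Funaki and Lebowitz \cite{FFL}, Liverani and Olla \cite{LO}, and Fritz, Liverani and Olla \cite{FLO}. For anharmonic chains, the Euler system was derived by Braxmeier-Even and Olla \cite{EO}, and its isothermal version by Fritz \cite{Fritz} and by Marchesani and Olla \cite{MO}. In these works the noise acts along the whole chain.

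Without bulk noise, Euler limits are known for solvable systems such as hard rods \cite{BDS} and harmonic chains \cite{BHO}. Deng, Hani and Ma \cite{DHM} derive fluid equations from hard spheres through the Boltzmann equation, so that the density vanishes and the pressure is that of an ideal gas. Canestrari, Liverani and Olla \cite{CLO} obtain the heat equation for a harmonic chain in which a deterministic chaotic force on each site replaces the noise.

We are not aware of an earlier Euler limit, or of an earlier proof of the ergodic hypothesis, for a three-dimensional interacting fluid at fixed density whose bulk dynamics is exactly \eqref{eq:newton}.

\subsection{Hypotheses and main results}

We write $\jb{q}=(1+|q|^2)^{1/2}$. The following is assumed throughout.

\begin{hypo}\label{hyp}
The boundary $\partial D$ is a smooth simple closed curve. The potential $U:\RR^3\to\RR$ is a non-increasing function of $|q|$. It extends holomorphically to a strip $\{|\operatorname{Im}q|<r_0\}$, where $|U(q)|\le C\jb{q}^{-5}$. Its Fourier transform $\hat U$ is not compactly supported.
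\end{hypo}

Examples are the positive multiples of $e^{-|q|^2/a^2}$, of $r_a^{-s}$ with $s\ge5$, and of $e^{-\kappa r_a}/r_a$, where $r_a=(a^2+|q|^2)^{1/2}$ and $a,\kappa>0$. The strength of $U$ and the size of $D$ are arbitrary.

Let $\tau_a$ be the shift $x_j\mapsto x_j-a$ on configurations of the infinite pipe. A \emph{state} is a shift-invariant law on configurations, with finite mean particle number and energy per unit length. It is \emph{Maxwellian} if, for some constant $u$, the vectors $p_j-u\be$ are independent standard Gaussians given the positions. A \emph{Gibbs state} is a Maxwellian state which satisfies the canonical DLR equations. This means that, given the number of particles in a bounded section of the pipe and the positions outside, the positions inside have a density proportional to $e^{-\sum U(q_i-q_j)}$, the sum being over the pairs with at least one member inside. The vacuum counts as a Gibbs state.

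Let $\omega_t$ be the configuration at time $t$ and $F_t$ its law. Let $\mu_{\rm eq}\propto e^{-H}$ be the equilibrium measure of the $N$ particles, and let $\Ent$ denote relative entropy.

\begin{thm}[Ergodic hypothesis]\label{thm:ergodic}
Assume that $N+\Ent(F_0|\mu_{\rm eq})\le CL$, and let $T_L\to\infty$ at any speed. Then the measures
\begin{equation}\label{eq:nuL}
\nu^L=\frac1{LT_L}\int_0^{T_L}\!\!\int_0^L\operatorname{Law}(\tau_a\omega_t)\,\d a\,\d t
\end{equation}
are tight, and each of their limit points is a mixture of ergodic Gibbs states.
\end{thm}

To define the pressure, set
\[ Z_{k,\ell}=\frac1{k!}\int_{([0,\ell]\times D)^k}e^{-\sum_{i<j}U(q_i-q_j)}\d q,\qquad f(\rho)=-\lim_{\ell\to\infty,\ k/\ell\to\rho}\frac{\log Z_{k,\ell}}{\ell},\qquad P=\rho f'-f . \]
The limit exists by Lemma \ref{lem:free}. We fix an open interval $\mathcal I\subset(0,\infty)$ on which $f$ is $C^3$ and $f''>0$.

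\begin{thm}[Euler limit]\label{thm:euler}
Let $(\rho,u)\in C^2([0,t_*]\times[0,1])$ solve \eqref{eq:euler}, with $\rho$ taking values in $\mathcal I$, and set $\lambda=f'(\rho)-u^2/2$. Assume that $N/L\to\int_0^1\rho(0,x)\,\d x$ and that $\Ent(F_0|\mu_{\rm loc})=o(L)$, where
\[ \mu_{\rm loc}\propto\exp\Big(-H+\sum_j\big[\lambda(0,x_j/L)+u(0,x_j/L)\,v_j\big]\Big). \]
Then, for every $t\in[0,t_*]$ and every $\varphi\in C([0,1])$,
\[ \lim_{L\to\infty}\EE\,\bigg|\frac1L\sum_j\varphi\Big(\frac{x_j(Lt)}L\Big)\binom{1}{v_j(Lt)}-\int_0^1\varphi(x)\binom{\rho}{\rho u}(t,x)\,\d x\bigg|=0. \]
\end{thm}

\begin{rmk}
The condition on $\mathcal I$ makes \eqref{eq:euler} a strictly hyperbolic system with regular coefficients. It holds on some interval $(0,\rho_*)$, by convergence of the Mayer series \cite[Chapter 4]{Ruelle}. Theorem \ref{thm:ergodic} holds at every density without such a condition.
\end{rmk}

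\begin{rmk}
Theorem \ref{thm:ergodic} also holds for the fully diffuse wall, which draws $v$ from the standard Gaussian law as well. The only change is that the averages $\Gamma^\pm$ of Section \ref{sec:limits} then include an integration in $v$.
\end{rmk}

\begin{rmk}
The wall is random, so the problem for an isolated Hamiltonian system is not settled here. Our limit is isothermal and has one macroscopic dimension. The proof gives no rate, and it does not cover singular or compactly supported potentials.
\end{rmk}

\subsection{Proof strategy}

The free energy is $O(L)$ and decreases, so that its dissipation per unit length and time vanishes. In a local limit, the transverse velocities of the particles \emph{arriving} at the wall are therefore Maxwellian, exactly as those of the particles leaving it. This information concerns only a hypersurface of phase space, and says nothing directly about axial velocities.

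To reach the bulk we use the tail of this exact Maxwellian. A particle of transverse speed $W\gg1$ crosses the pipe along a chord in a time of order $1/W$. We compare the law of its environment at the two ends of the chord. At leading order, this law turns out to be the same at all points of the wall, up to a Boltzmann factor. At order $1/W$, it satisfies a Liouville equation in which the potential of the fast particle is averaged along the chord. Since the X-ray transform is injective, the average can be removed. We obtain a single measure that solves the Liouville equation for the fluid coupled to a \emph{bead}, a particle sliding on a line parallel to the axis, \emph{wherever this line is placed}.

Subtracting the equations for two lines gives a Gaussian integration by parts in the velocities. This is the classical KMS condition for certain observables. The mechanism is related to the derivation of KMS from stability under local perturbations by Aizenman, Gallavotti, Goldstein and Lebowitz \cite{AGGL}; here the perturbations are supplied by the dynamics. With two beads, their mutual interaction allows us to move the perturbation along the axis, and a deconvolution then shows that all velocities are Maxwellian.

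Several tools are borrowed. We bound the wall flux with the multiplier $n(y)\cdot w$, and we control the fast particles with a Lyapunov function built from the flight time. Both devices come from kinetic equations with diffuse walls, see Bernou \cite[Section 3]{Bernou}. Our weighted energy is in the tradition of Dobrushin and Fritz \cite{DF}. The passage from Maxwellian velocities to the DLR equations follows \cite{OVY,AKR}. Theorem \ref{thm:euler} is deduced from Theorem \ref{thm:ergodic} by Yau's relative entropy method \cite{Yau}.

\subsection{Plan of the paper}

Section \ref{sec:setting} collects the thermodynamic facts and sets up a calculus on infinite configurations. Section \ref{sec:limits} derives the equation satisfied by local limits. Beads are constructed in Section \ref{sec:beads} and used in Section \ref{sec:kms} to obtain the KMS condition. The two theorems are proved in Section \ref{sec:main}.

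\section{Setting and preliminary results}\label{sec:setting}

We extend $n$ smoothly to $\bar D$. We fix a smooth non-increasing function $\zeta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The integral of $g$ against a measure $\mu$ is written $\mu(g)$, and $\Li$ is the derivative along the flow \eqref{eq:newton}.

By Hypothesis \ref{hyp}, $U$ is positive, its derivatives are $O(\jb q^{-5})$, and $\nabla U(q)$ is a non-positive multiple of $q$. Let
\[ \varepsilon_j=1+\tfrac12|p_j|^2+\tfrac12\sum_{i\ne j}U(q_i-q_j), \]
and let $N_k$ be the number of particles with $x_j\in[k,k+1)$. Since $U$ is bounded from below on bounded sets,
\begin{equation}\label{eq:super}
N_k^2\le C\sum_{x_j\in[k,k+1)}\varepsilon_j,\qquad\text{hence}\qquad\sum_{i,j}\jb{x_i-x_j}^{-2}\le C(N+H).
\end{equation}

\subsection{The finite system}

\begin{lemma}\label{lem:dyn}
If $F_0$ is absolutely continuous, the process is almost surely defined for all times, with finitely many collisions in bounded time intervals. The measure $\mu_{\rm eq}$ is invariant, and the stationary process is invariant under reversal of time and velocities.
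\end{lemma}

\begin{proof}
We recall the classical argument, see \cite{GLP}. The flux of $\mu_{\rm eq}$ through the boundary of phase space is a finite measure. Trajectories which graze the boundary, meet one of its corners, or leave it and never return form a null set. By Liouville's theorem, the flow maps the post-collisional flux measure onto the pre-collisional one. The reflection laws map the latter onto the former. Successive collisions thus form a stationary chain with positive flight times, whose sum diverges by Poincar\'e recurrence. Its suspension has marginal $\mu_{\rm eq}$ on the invariant set of trajectories that meet the boundary; on the complement the motion is Hamiltonian. Both steps of the chain are symmetric under reversal.
\end{proof}

\begin{lemma}\label{lem:free}
There is a continuous convex function $f$ on $[0,\infty)$ such that, for every $K$, $\sup_{k\le K\ell}|\ell^{-1}\log Z_{k,\ell}+f(k/\ell)|\to0$ as $\ell\to\infty$.
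\end{lemma}

\begin{proof}
Jensen's inequality in the last variable gives $e^{-Ck/\ell}\le(k+1)Z_{k+1,\ell}/(\ell|D|Z_{k,\ell})\le1$. By Stirling's formula, the interpolated functions $k/\ell\mapsto-\ell^{-1}\log Z_{k,\ell}$ are therefore relatively compact for locally uniform convergence. Now place $k_i\le K\ell$ particles in each of $m$ sections of length $\ell$, separated by gaps of length $\sqrt\ell$. The interaction between sections is at most $C_Km$, so
\begin{equation}\label{eq:glue}
Z_{k_1+\dots+k_m,\ell'}\ge e^{-C_Km}\prod_iZ_{k_i,\ell}\qquad\text{if }\ell'\ge m(\ell+\sqrt\ell).
\end{equation}
Letting $\ell'\to\infty$ and then $\ell\to\infty$, any two limit points satisfy $\tilde f(s\rho+(1-s)\rho')\le sf(\rho)+(1-s)f(\rho')$ for $s\in[0,1]$. This gives uniqueness and convexity.
\end{proof}

The free energy $\mathcal F(F)=\Ent(F|\mu_{\rm eq})-\log Z_{N,L}$ is non-increasing along the evolution, by Lemma \ref{lem:dyn}. Let $\varpi_\ell=\sum_k\frac1{k!}((2\pi)^{-3/2}\d q\,\d p)^{\otimes k}$, a measure on the finite configurations of a section of length $\ell$. Cover the pipe by disjoint sections of this length, and let $\Psi_i$ be a function of the particles in the $i$-th one. We apply the entropy inequality and drop the non-negative interactions between sections. This yields
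\begin{equation}\label{eq:block}
\sum_i F(\Psi_i)\le\mathcal F(F)+\sum_i\log\varpi_\ell\big(e^{\Psi_i-H}\big).
\end{equation}

\subsection{The pressure of a Gibbs state}

With sums running over the particles of the section $0\le x\le\ell$, define
\begin{align*}
\hat\rho&=\frac1\ell\sum_j1,& \hat e&=\frac1\ell\Big[\sum_j\big(1+\tfrac12|p_j|^2\big)+\sum_{i<j}U(q_i-q_j)\Big],\\
\hat m&=\frac1\ell\sum_jv_j,& \hat\Pi&=\frac1\ell\Big[\sum_jv_j^2-\sum_{i<j}(x_i-x_j)\,\partial_xU(q_i-q_j)\Big].
\end{align*}
By \eqref{eq:super}, all four are bounded by $C\hat e$. Under an ergodic state they converge in $L^1$ to constants as $\ell\to\infty$, since pairs with only one member in the section are negligible.

\begin{lemma}[Virial theorem]\label{lem:virial}
Let $\Theta$ be an ergodic Gibbs state with density $\bar\rho>0$ and mean velocity $\bar u$. Then $f$ is differentiable at $\bar\rho$, and $\hat\Pi\to\bar\rho\bar u^2+P(\bar\rho)$.
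\end{lemma}

\begin{proof}
For $\alpha>0$, let $U_\alpha=\sum_{i<j}U(\alpha(x_i-x_j),y_i-y_j)$, the sum being over the section. Then $U_\alpha/\ell$ converges to a $C^1$ function $\upsilon(\alpha)$, and $\hat\Pi\to\bar\rho(1+\bar u^2)-\upsilon'(1)$.

Condition on the outside positions and on $k=\ell\hat\rho$, and let $Z'$ be the conditional partition function. Since $U\ge0$, the conditional mean of $e^{U_1-U_\alpha}$ is at most $\alpha^{-k}Z_{k,\alpha\ell}/Z'$. Keeping the particles at distance $\sqrt\ell$ from the ends gives $Z'\ge e^{-k\delta_\ell}Z_{k,\ell-2\sqrt\ell}$. Here $\delta_\ell$ is the maximum of the outside potential on the smaller section, and $\Theta(\delta_\ell)\to0$. Markov's inequality and Lemma \ref{lem:free} now imply
\[ \alpha f(\bar\rho/\alpha)\le f(\bar\rho)+\upsilon(\alpha)-\upsilon(1)-\bar\rho\log\alpha. \]
The left side is convex in $\alpha$, the right side is $C^1$, and they agree at $\alpha=1$. The left side is thus differentiable there, and $P(\bar\rho)=\bar\rho-\upsilon'(1)$.
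\end{proof}

\subsection{Infinite configurations and test functions}

Let $\Z=\RR\times\bar D\times\RR^3$. A configuration is a locally finite measure $\omega=\sum_j\delta_{z_j}$ on $\Z$. Set
\[ \theta(x)=\jb x^{-3/2},\qquad E_0(\omega)=\sum_j\theta(x_j)\varepsilon_j,\qquad\X=\{(\omega,E):E_0(\omega)\le E<\infty\}, \]
with the vague topology on $\omega$. On $\X$ we have
\begin{equation}\label{eq:growth}
|p_j|\le CE^{1/2}\jb{x_j}^{3/4},\qquad\sum_k\theta(k)N_k^2\le CE .
\end{equation}
As $E_0$ is lower semicontinuous, the sets $\{E\le K\}$ are compact, so $\X$ is locally compact.

We call $E-E_0$ the \emph{defect}. We denote points of $\X$ simply by $\omega$ and view $E$ as a function. Shifts, and the addition or removal of a particle, are performed at fixed defect. These operations are continuous, because the resulting changes of $E_0$ are series that converge uniformly on compact sets. Finite configurations are embedded in $\X$ with zero defect. They are dense, since one distant fast particle can imitate any defect.

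\begin{defi}\label{def:test}
Let $S$ be a finite-dimensional manifold of parameters. A continuous function $g$ on $S\times\X$ is \emph{regular} if it satisfies the following two conditions.
\begin{enumerate}
\item It is $C^1$ on configurations with a given finite number of particles, and the functions $\nabla_sg$, $\Li g$ and $(s,z,\omega)\mapsto\nabla_zg(s,\omega+\delta_z)$ extend continuously to all $\omega\in\X$.
\item For each compact set there is $R$ such that, on this set, $\nabla_{p_j}g=c_j\theta(x_j)p_j$ with scalars $|c_j|\le R$ whenever $|x_j|\ge R$.
\end{enumerate}
A \emph{test function} is a regular function with compact support. It is \emph{admissible} if
\[ \int_{\RR^2}(w\cdot n(y))\,e^{-|w|^2/2}\,g(s,\omega+\delta_{(x,y,v,w)})\,\d w=0\qquad\text{for all }s,\omega,x,v\text{ and }y\in\partial D. \]
A function is \emph{specular} if it is unchanged by the reflection $w\mapsto w-2(w\cdot n)n$ of any particle lying on the wall.
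\end{defi}

Specular test functions are admissible, and they form an algebra. Regularity is preserved by smooth compositions, by shifts, by integration over compact sets of parameters or shifts, and by passing to $(s,z,\omega)\mapsto g(s,\omega+\delta_z)$. If $g$ is regular and $a$ is a continuous vector field vanishing at infinity, the series $\sum_ja(q_j)\cdot\nabla_{p_j}g$ converges uniformly on compact sets. It follows that, for a test function $\phi$ having $z\in\Z$ among its parameters,
\[ \Sigma\phi(\omega):=\sum_j\phi(z_j,\omega-\delta_{z_j}) \]
is a test function. The sums $\sum_j\varphi(z_j)$, with $\varphi$ smooth and vanishing for large $|x|$, are regular. So is the potential $\sU(q,\omega)=\sum_jU(q-q_j)$.

\begin{lemma}\label{lem:E}
The function $E$ is regular and specular, and $|\Li E|\le CE^{3/2}$.
\end{lemma}

\begin{proof}
Only $\Li E$ needs attention. On finite configurations,
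\[ \Li E=\sum_j\theta'(x_j)v_j\varepsilon_j+\frac12\sum_{i\ne j}\big(\theta(x_i)-\theta(x_j)\big)\,p_j\cdot\nabla U(q_j-q_i). \]
By \eqref{eq:growth}, the terms of the first sum are at most $CE^{1/2}\jb{x_j}^{-1/4}\theta(x_j)\varepsilon_j$. Distinguishing whether $|x-x'|\le\jb x/2$ or not, one finds
\[ |\theta(x)-\theta(x')|\le C\jb x^{-1}\jb{x-x'}^{7/4}\sqrt{\theta(x)\theta(x')}. \]
The terms of the second sum are thus at most
\[ CE^{1/2}\big(\jb{x_i}+\jb{x_j}\big)^{-1/4}\sqrt{\theta(x_i)\theta(x_j)}\,\jb{x_i-x_j}^{-3}. \]
By \eqref{eq:growth} again, both series are bounded by $CE^{3/2}$ and converge uniformly on compact sets.
\end{proof}

Let $\X^\circ\subset\X$ be the set where every particle lying on the wall has $w\cdot n=0$.

\begin{lemma}\label{lem:sep}
There is a countable family $\mathcal C$ of specular test functions with the following property. If two Radon measures on $S\times\X$ agree on $\mathcal C$, and one of them is carried by $S\times\X^\circ$, then they are equal.
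\end{lemma}

\begin{proof}
Consider products of a function $\psi(s,E)\in C_c^\infty$ and of finitely many sums $\sum_j\varphi(z_j)$, where $\varphi\in C_c^\infty(\Z)$ is invariant under reflection at the wall. Taking $\psi$ and $\varphi$ in countable dense sets, we get a multiplicative family $\mathcal C$. It separates two points unless they differ by reflections of particles on the wall. A compact subset of $S\times\X^\circ$ is therefore the preimage of its image in $\RR^{\mathcal C}$, and belongs to $\sigma(\mathcal C)$. The measures agree on $\sigma(\mathcal C)$ by the monotone class theorem, and we conclude by inner regularity.
\end{proof}

Finally, for a function $A$ on $\X$ we write
\[ A_\ell=\frac1\ell\int_\ell^{2\ell}A\circ\tau_a\,\d a,\qquad\theta_\ell(x)=\frac1\ell\int_\ell^{2\ell}\theta(x-a)\,\d a. \]
We have $\int\theta_\ell\le C$ and $\theta_\ell\le C/\ell$. If $A$ is a test function, then
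\begin{equation}\label{eq:Al}
\Li A_\ell=(\Li A)_\ell,\qquad|\nabla_{p_j}A_\ell|\le C\theta_\ell(x_j)\jb{p_j},\qquad|\nabla_{w_j}A_\ell|\le C\theta_\ell(x_j)\jb{w_j}.
\end{equation}

\section{Wall flux and local limits}\label{sec:limits}

We work here under the assumptions of Theorem \ref{thm:ergodic}. The ergodic components of a local limit are not known to be stationary in time. We therefore arrange them into time-dependent solutions.

\begin{defi}
A \emph{thermal path} on $I=(0,T)$ is a measurable family $(\nu_t)$ of ergodic states, defined for almost every $t$, with the following properties. First, $\int_I\nu_t(E)\,\d t<\infty$. Second, $\nu_t$-almost surely the defect vanishes and the positions are distinct and off the wall. Third, for every admissible test function $g$ on $I\times\X$,
\begin{equation}\label{eq:path}
\int_I\nu_t(\partial_tg+\Li g)\,\d t=0 .
\end{equation}
\end{defi}

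The goal of this section is the following decomposition.

\begin{prop}\label{prop:paths}
Let $\nu=\int\Theta\,\QQ(\d\Theta)$ be the ergodic decomposition of a limit point of $(\nu^L)$. For every $T>0$, there is a random thermal path on $(0,T)$ such that each $\nu_t$ has law $\QQ$.
\end{prop}

We begin with two a priori estimates.

\begin{lemma}\label{lem:tight}
We have $\EE H(\omega_t)\le CL$ for all $t$, and $(\nu^L)$ is tight on $\X$. Every limit point $\nu$ is shift-invariant, satisfies $\nu(E)<\infty$, and has zero defect. Its marginal on a section of length $\ell$ is absolutely continuous with respect to $\varpi_\ell$.
\end{lemma}

\begin{proof}
We have $\mathcal F(F_t)\le\mathcal F(F_0)\le CL$. The energy bound is \eqref{eq:block} with one section and $\Psi=H/2$. It gives $\nu^L(E)\le C$, hence tightness, and shift invariance follows from \eqref{eq:nuL}. The continuous non-negative function $E-\sum_j\zeta(|x_j|/R)\theta(x_j)\varepsilon_j$ has mean at most $CR^{-1/2}$ under $\nu^L$, hence under $\nu$. So the defect vanishes.

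Let $O$ be an open set of configurations of a section, with $0<\varpi_\ell(O)<1$. Apply \eqref{eq:block} to the translates of $|\log\varpi_\ell(O)|\one_O$, and average over the position of the partition. This gives $\nu^L(O)\le C_\ell/|\log\varpi_\ell(O)|$, a bound which passes to $\nu$.
\end{proof}

\begin{lemma}[Number of wall collisions]\label{lem:flux}
The number $\mathcal N$ of collisions with the lateral wall during $[0,T_L]$ satisfies $\EE\mathcal N\le CL(1+T_L)$.
\end{lemma}

\begin{proof}
Let $B=\sum_jn(y_j)\cdot w_j$. By \eqref{eq:super}, $|B|+|\Li B|\le C(N+H)$. At a wall collision with outgoing velocity $w^+$, the quantity $B$ decreases by at least $|n\cdot w^+|$, whose conditional mean is $\sqrt{\pi/2}$. It remains to integrate in time and take expectations.
\end{proof}

We shall use the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT} in the following form. Let $c=(c^i)_{i\ge1}$ be a Borel vector field on $\RR^{\mathbb N}$, each component of which is bounded. Let $\mu$ be a probability measure such that $\mu(\sum_ic^i\partial_iG)=0$ for all bounded smooth $G$ with bounded derivatives that depend on finitely many coordinates. Then, for every $T$, there is a random integral curve of $c$ on $[0,T]$ whose law at each time is $\mu$.

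\begin{proof}[Proof of Proposition \ref{prop:paths}]
\step{1} Let $A^1,\dots,A^k$ be admissible test functions on $\X$, let $G$ be smooth, and set $g=G(A^1_\ell,\dots,A^k_\ell)$. We show that $|\nu(\Li g)|\le C/\ell$.

Let $\Gamma=\int_R^{L-R}g\circ\tau_a\,\d a$. By the second condition of Definition \ref{def:test}, we can choose $R=R(\ell)$ so that $\Gamma$ is unchanged by reflections at the ends of the pipe. At a lateral collision, view $\Gamma$ as a function of the transverse velocity $w$ of the colliding particle. By \eqref{eq:Al}, $|\Gamma(w)-\Gamma(0)|\le C\jb w^2$. Set $\Gamma^\pm=\int\Gamma(\pm w)M_y(\d w)$. If $w^-$ and $w^+$ are the velocities before and after the collision, the jump of $\Gamma$ is
\[ \big(\Gamma(w^+)-\Gamma^+\big)+\big(\Gamma^+-\Gamma^-\big)+\big(\Gamma^--\Gamma(w^-)\big). \]
The sum of the first terms over all collisions has mean zero. For the second term, expand $G$ to first order around its argument at $w=0$. The constant and linear parts do not contribute, by admissibility. Hence $|\Gamma^+-\Gamma^-|\le C\int\theta_\ell^2\le C/\ell$.

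Let $\mathcal S$ be the sum of the third terms. By Lemma \ref{lem:dyn}, in the stationary process read backwards, $-w^-$ is drawn from $M_y$ independently of the past. Thus $\exp(\pm\epsilon\mathcal S-C\epsilon^2\mathcal N)$ has mean at most $1$ at equilibrium, for small $\epsilon$. The relative entropy of our process with respect to the stationary one equals $\Ent(F_0|\mu_{\rm eq})$. The entropy inequality gives
\[ \epsilon\,|\EE\mathcal S|\le CL+C\epsilon^2\,\EE\mathcal N . \]
We take $\epsilon=T_L^{-1/2}$, and use Lemma \ref{lem:flux} and $|\Gamma|\le CL$, to get
\[ |\nu^L(\Li g)|\le C\big(\ell^{-1}+T_L^{-1/2}+R/L\big). \]
Since $\Li g$ is bounded and continuous, the claim follows.

\step{2} Letting $\ell\to\infty$, the ergodic theorem yields
\[ \int\sum_i\partial_iG\big(\Theta(A^1),\dots,\Theta(A^k)\big)\,\Theta(\Li A^i)\,\QQ(\d\Theta)=0. \]
Choose a sequence $(A^i)$ of admissible test functions which contains $\mathcal C$ and is dense among them for the norm $\|A\|_\infty+\|\Li A\|_\infty$. This is possible because $C_0(\X)$ is separable. By Lemma \ref{lem:tight}, $\QQ$ is carried by a Borel set of ergodic states with zero defect and with distinct positions off the wall. On this set, $\Theta\mapsto(\Theta(A^i))_i$ is injective by Lemma \ref{lem:sep}. It therefore has a Borel image and a Borel inverse.

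Define $c^i=\Theta(\Li A^i)$ on the image, and $c^i=0$ elsewhere. The superposition principle provides a random family $(\nu_t)$, with $\nu_t$ of law $\QQ$, such that $\frac{\d}{\d t}\nu_t(A^i)=\nu_t(\Li A^i)$ for all $i$. By density, this holds in the sense of distributions for every admissible test function on $\X$. Mollifying in time gives \eqref{eq:path}.
\end{proof}

\section{Fast particles as beads}\label{sec:beads}

In this section and the next we fix a thermal path $(\nu_t)_{t\in I}$. For $b\ge0$, let $\Y_b=I\times\RR^{2b}\times\X$, with points $(t,(X_i,V_i)_{i\le b},\omega)$. The pair $(X_i,V_i)$ is the axial position and velocity of the $i$-th bead. Given transverse positions $\bY=(Y_1,\dots,Y_b)\in\bar D^b$, set $Q_i=(X_i,Y_i)$ and
\[ \sV_\bY=\sum_i\sU(Q_i,\omega)+\sum_{i<i'}U(Q_i-Q_{i'}). \]
We introduce the operators
\begin{equation}\label{eq:K}
\K_\bY=\partial_t+\Li+\sum_iV_i\partial_{X_i}-\sum_i\partial_{X_i}\sV_\bY\,(\partial_{V_i}-V_i)-\sum_j\nabla_{q_j}\sV_\bY\cdot(\nabla_{p_j}-p_j).
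\end{equation}
This is the Liouville operator of the fluid coupled to the beads, conjugated by $e^{\sV_\bY}$.

\begin{defi}
A \emph{$b$-bead solution} is a non-negative Radon measure $\mm$ on $\Y_b$, carried by $\{\omega\in\X^\circ\}$, such that $\mm(\K_\bY g)=0$ for all admissible test functions $g$ and all $\bY\in\bar D^b$.
\end{defi}

In particular, $\mm^0=\d t\,\nu_t$ is a $0$-bead solution. For any bead solution and any specular test function $g$ independent of $t$, we have $\mm(\psi'g+\psi\K_\bY g)=0$ for $\psi\in C_c^\infty(I)$. The time marginal of $g\,\mm$ thus has a measure as its derivative, and so it is absolutely continuous. Consequently
\begin{equation}\label{eq:time}
\mm=\d t\,\mm_t,\qquad\frac{\d}{\d t}\mm_t(g)=\mm_t(\K_\bY g)\in L^1_{\rm loc}(I).
\end{equation}
We always use the continuous version of $t\mapsto\mm_t(g)$.

\subsection{Adding a bead}

We identify $\Z\times\Y_b$ with $\bar D\times\RR^2\times\Y_{b+1}$, by viewing the axial coordinates $(x,v)$ of a tagged particle as $(X_{b+1},V_{b+1})$. On this space, let
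\[ h=e^{|w|^2/2+\sU(q,\omega)},\qquad J\phi=\int_{\RR^2}(w\cdot n(y))\,\phi\,\d w . \]
Admissibility of $\phi$ refers only to the particles of $\omega$, the tagged particle being a parameter. We fix $\chi_0\in C_c^\infty(\bar D\times(\RR^2\setminus\{0\}))$ with $J\chi_0=1$ on $\partial D$.

\begin{prop}\label{prop:bead}
For every $b$-bead solution $\mm$, there is a $(b+1)$-bead solution $\mm'$ such that
\begin{equation}\label{eq:green}
\mm\big(\K_\bY\Sigma(h\phi)\big)=\mm'\Big(\int_{\partial D}J\phi\Big)
\end{equation}
for all $\bY\in\bar D^b$ and all admissible test functions $\phi$ on $\bar D\times\RR^2\times\Y_{b+1}$.
\end{prop}

\begin{proof}
\step{1: equation for the tagged particle} Let $\sB=\sum_{i\le b}U(q-Q_i)$. When one particle $z$ is singled out, $\K_\bY$ acts as
\[ \K_\bY+p\cdot\nabla_q-\nabla_q\sU\cdot\nabla_p-\sum_j\nabla_{q_j}\sU\cdot\nabla_{p_j}-\nabla_q\sB\cdot(\nabla_p-p)-\sum_{i\le b}\partial_{X_i}\sB\,(\partial_{V_i}-V_i). \]
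The first-order part of this operator maps $\log h$ to $\sum_jp_j\cdot\nabla_{q_j}\sU+v\,\partial_x\sU-w\cdot\nabla_y\sB$. Since $\sV_{(\bY,y)}=\sV_\bY+\sU+\sB$, we obtain $\K_\bY\Sigma(h\phi)=\Sigma(h\T_1\phi)$, where, for $W\ge1$,
\[ \T_W=W\,w\cdot\nabla_y-W^{-1}\nabla_y(\sU+\sB)\cdot\nabla_w+\K_{(\bY,y)} . \]
Define a Radon measure $\cc$ by $\cc(\phi)=\mm(\Sigma(h\phi))$. If $\phi$ is admissible and $J\phi=0$ on $\partial D$, then $\Sigma(h\phi)$ is admissible, so that $\cc(\T_1\phi)=0$.

For an admissible test function $\psi$ on $\bar D\times\Y_{b+1}$, set $\jj(\psi)=\cc(\T_1(\chi_0\psi))$. By the previous remark, $\jj(\psi)$ depends only on the values of $\psi$ for $y\in\partial D$. Now let $\phi^W=W^{-2}\phi(y,w/W,\cdot)$ and $\cc_W(\phi)=\cc(\phi^W)$. The function $\phi^W-W\chi_0J\phi$ is annihilated by $J$ on $\partial D$. Hence, for all admissible test functions $\phi$,
\begin{equation}\label{eq:scaled}
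\cc_W(\T_W\phi)=W\,\jj(J\phi).
\end{equation}

\step{2: a Lyapunov bound} We show that the measures $\cc_W$ are bounded on compact subsets of $\{w\ne0\}$, uniformly for large $W$. With $R>\max_{\bar D}|y|$, let
\[ \Lambda=|w|^2+|w|^{-2}+\frac1{t(T-t)}+\sum_{i\le b+1}(X_i^2+V_i^2)+E,\qquad\sigma=\frac{y\cdot w+R|w|}{|w|^2}. \]
The sublevel sets of $\Lambda$ are compact. The function $\sigma$ measures time along a chord: $w\cdot\nabla_y\sigma=1$ and $0\le\sigma\le2R\Lambda^{1/2}$.

Fix $K\ge1$, and let $\T_W'$ be the first-order part of $\T_W$. Since $\Lambda$ does not depend on $y$, Lemma \ref{lem:E} gives $|\T_W'\Lambda|\le C_K$ on $\{\Lambda\le3K\}$, uniformly in $W$. On the same set, $\T'_W\sigma=W+O(1/W)$. Put
\[ \Lambda_W=\Lambda-2C_K\sigma/W,\qquad\phi_W=\sigma\,\zeta(\Lambda_W/K). \]
For large $W$, the specular test function $\phi_W$ is supported in $\{\Lambda\le3K\}$, and $\T_W'\Lambda_W\le0$ there. As $\zeta'\le0$,
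\[ \T_W\phi_W\ge(W-C)\,\zeta(\Lambda_W/K)\ge\tfrac12W\,\one_{\{\Lambda\le K\}} . \]
Moreover, $J\phi_W$ is a smooth function of $(y,t,X_i,V_i,E)$ whose support and $C^1$ norm are controlled uniformly in $W$. So $\jj(J\phi_W)$ is bounded, and \eqref{eq:scaled} bounds $\cc_W(\Lambda\le K)$.

Along a sequence $W\to\infty$, the measures $\cc_W$ therefore converge vaguely on $\{w\ne0\}$ to some $\cc_\infty$, which does not depend on $\bY$. Dividing \eqref{eq:scaled} by $W$, we get
\begin{equation}\label{eq:order0}
\cc_\infty(w\cdot\nabla_y\phi)=\jj(J\phi)
\end{equation}
for admissible test functions supported in $\{w\ne0\}$. Next, let $\chi\in C_c^\infty(\bar D\times(\RR^2\setminus\{0\}))$ be even in $w$ and satisfy $w\cdot\nabla_y\chi=0$. Let $g$ be an admissible test function on $\Y_{b+1}$. For $\phi=\chi g$, both terms of order $W$ in \eqref{eq:scaled} vanish identically, and we find
\begin{equation}\label{eq:order1}
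\cc_\infty\big(\chi\,\K_{(\bY,y)}g\big)=0 .
\end{equation}

\step{3: particles on the wall} Let $d$ be a smooth defining function of $D$, positive inside. Take a specular test function $g\ge0$ and $0\le\varphi\in C_c^\infty(\Z)$. The function
\[ g_\delta=g\sum_j\varphi(z_j)\,\big(w_j\cdot\nabla d(y_j)\big)\,d(y_j)\,\zeta\big(d(y_j)/\delta\big) \]
is specular. As $\delta\to0$, $\K_{(\bY,y)}g_\delta$ converges boundedly to $g\sum_{y_j\in\partial D}\varphi(z_j)(w_j\cdot\nabla d(y_j))^2$. Using \eqref{eq:order1} with $\chi=\chi(|w|)\ge0$, we see that $\cc_\infty$ is carried by $\{\omega\in\X^\circ\}$.

\step{4: leading order} Fix a specular test function $g$ on $\Y_{b+1}$. The map $\psi\mapsto\jj(\psi(y)g)$ defines a distribution on $\partial D$. For $\gamma\in C_c^\infty(\RR^2\setminus\{0\})$, let
\[ \chi=\gamma(w)e^{i\,y\wedge w},\qquad\Psi(y)=\int\chi\,\d w, \]
where $y\wedge w=y_1w_2-y_2w_1$. Then $w\cdot\nabla_y\chi=0$ and $J\chi=i\,n\wedge\nabla\Psi$. By \eqref{eq:order0}, our distribution annihilates the tangential derivative of $\Psi$. Such functions $\Psi$ are dense in $C^\infty(\bar D)$, because a compactly supported distribution whose Fourier transform vanishes off the origin is zero. Since $\partial D$ is connected, there is a number $\beta(g)$ such that $\jj(\psi g)=\beta(g)\int_{\partial D}\psi$.

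Every $\eta\in C_c^\infty(\bar D\times(\RR^2\setminus\{0\}))$ can be written $w\cdot\nabla_y\chi$, by extending it and integrating along lines. By \eqref{eq:order0} and the divergence theorem, $\cc_\infty(\eta g)=\beta(g)\iint\eta\,\d y\,\d w$. Step 3 and Lemma \ref{lem:sep} then give
\[ \cc_\infty=\d y\,\d w\otimes\mm' \]
for a Radon measure $\mm'$ on $\Y_{b+1}$ carried by $\{\omega\in\X^\circ\}$. Applying \eqref{eq:order0} to $\chi_0J\phi$ shows that $\jj(J\phi)=\mm'(\int_{\partial D}J\phi)$. Together with \eqref{eq:scaled} for $W=1$, this is \eqref{eq:green}.

\step{5: next order} In \eqref{eq:order1}, take $\chi=\gamma(w)\cos(y\wedge w)$ with $\gamma$ even, and then $\chi=\gamma(w)\sin(y\wedge w)$ with $\gamma$ odd. It follows that the Fourier transform of $y\mapsto\one_D(y)\,\mm'(\K_{(\bY,y)}g)$ vanishes. By continuity, $\mm'(\K_{(\bY,y)}g)=0$ for every $y\in\bar D$.
\end{proof}

We apply the proposition twice, starting from $\mm^0$, and call the results $\mm^1$ and $\mm^2$. By \eqref{eq:green} and Lemma \ref{lem:sep}, their restrictions to an open time interval are determined by the restriction of $\mm^0$, in a way that commutes with time translations.

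\subsection{The fluid far from the beads}

The measures $\mm^b_t$ might be singular with respect to $\nu_t$. They have nevertheless the same spatial averages.

\begin{lemma}\label{lem:far}
For $b\le2$ and $A\in C_c(\X)$, we have $A_\ell-\nu_t(A)\to0$ in $L^1_{\rm loc}(\mm^b)$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
For $b=0$ this is the ergodic theorem. Assume it for $b$, and let first $A$ be a specular test function. By \eqref{eq:time}, $t\mapsto\nu_t(A)$ is Lipschitz. Let $\alpha_\ell(t)$ be smooth functions converging uniformly to it, with uniformly bounded derivatives. For a specular test function $g\ge0$ on $\Y_{b+1}$, apply \eqref{eq:green} to $\phi=\chi_0g\,(A_\ell-\alpha_\ell)^2$. With $\cc$ as in the previous proof, \eqref{eq:Al} gives
\[ |\partial D|\;\mm^{b+1}\big(g(A_\ell-\alpha_\ell)^2\big)=\cc(\T_1\phi)\le C\,\cc\big(\one_{\operatorname{supp}(\chi_0g)}|A_\ell-\alpha_\ell|\big). \]
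Since $A$ is uniformly continuous, removing a given particle from a given configuration changes $A_\ell$ by $o(1)$. The right side thus tends to zero by the induction hypothesis.

Along a subsequence of any given sequence, we now have $A_\ell\to\nu_t(A)$ for all $A\in\mathcal C$, $\mm^{b+1}$-almost everywhere. By Lemma \ref{lem:sep}, the measures $\ell^{-1}\int_\ell^{2\ell}\delta_{\tau_a\omega}\,\d a$ then converge vaguely to $\nu_t$. This proves the claim for all $A\in C_c(\X)$.
\end{proof}

\begin{lemma}\label{lem:second}
If $\mm^1\ne0$, then $\mm^2(X_2>X_1)>0$.
\end{lemma}

\begin{proof}
Choose a specular test function $g\ge0$ on $\RR^2\times\X$ such that $m(t)=\mm^1_t(g)$ is not identically zero. Set $B=\Sigma(h\chi_0g)$, a test function on $\X$. By \eqref{eq:green} with $b=0$,
\[ \int_I\big(\psi'\,\nu_t(B)+\psi\,\nu_t(\Li B)\big)\d t=|\partial D|\int_I\psi\,m\,\d t \]
for $\psi\in C_c^\infty(I)$, and by approximation for absolutely continuous $\psi$ with compact support. Using \eqref{eq:Al}, Lemma \ref{lem:far} and \eqref{eq:time}, we deduce that
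\begin{align*}
\mm^1\big(\K_\bY(\psi gB_\ell)\big)&=\mm^1\big(B_\ell\,\K_\bY(\psi g)+\psi g\,(\Li B)_\ell\big)+O(1/\ell)\\
&\longrightarrow\int_I\big((\psi m)'\,\nu_t(B)+\psi m\,\nu_t(\Li B)\big)\d t=|\partial D|\int_I\psi\,m^2\,\d t .
\end{align*}
The limit is positive for a suitable $\psi$. On the other hand, $\psi gB_\ell=\Sigma(h\phi_\ell)$ with
\[ \phi_\ell=\psi(t)\,g(X_1,V_1,\omega+\delta_z)\,\chi_0(y,w)\,\frac1\ell\int_\ell^{2\ell}g(X_2-a,V_2,\tau_a\omega)\,\d a . \]
This is a specular test function, supported in $\{X_2>X_1\}$ for large $\ell$. We conclude by \eqref{eq:green} with $b=1$.
\end{proof}

\section{KMS condition}\label{sec:kms}

We now exploit the freedom in the choice of $\bY$.

\begin{prop}\label{prop:maxwell}
Assume that $\mm^1\ne0$. There is a specular test function $g_*\ge0$ on $\RR^4\times\X$ such that $\mm^2_t(g_*)$ is not identically zero, and $\nu_t$ is Maxwellian for almost every $t$ with $\mm^2_t(g_*)>0$.
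\end{prop}

The proof requires a deconvolution lemma.

\begin{lemma}\label{lem:deconv}
Let $\mu$ be an $\RR^3$-valued measure carried by $\RR\times\bar D$, with $\int\theta(x)\,\d|\mu|<\infty$. Set $\Psi(q)=\int\nabla U(q'-q)\cdot\mu(\d q')$. If $\nabla_y\Psi=0$ on a non-empty open set, then $\dv\mu=0$ in $\RR^3$.
\end{lemma}

\begin{proof}
By Hypothesis \ref{hyp}, $\Psi$ is real-analytic on $\RR^3$ and tends to zero as $|y|\to\infty$ with $x$ fixed. Hence $\Psi=0$, that is, $U*\dv\mu=0$.

The function $U$ belongs to the convolution algebra $L^1(\RR^3,\jb q^{3/2}\d q)$. Wiener's lemma for this algebra \cite{RS} states that an element $\varphi$ whose Fourier transform has compact support in $\{\hat U\ne0\}$ can be written $\varphi=\varphi_1*U$, with $\varphi_1$ in the algebra. Thus $\varphi*\dv\mu=0$ for every such Schwartz function, and the Fourier transform of $\dv\mu$ vanishes on $\{\hat U\ne0\}$.

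This open set is rotation invariant and unbounded, so it meets every plane of fixed axial frequency. Since $\mu$ has bounded support in $y$, the Fourier transform of $\dv\mu$, once tested in the axial frequency, is an entire function of the transverse frequency. It therefore vanishes everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:maxwell}]
We use the variables
\[ X=\tfrac12(X_1+X_2),\qquad V=\tfrac12(V_1+V_2),\qquad r=X_2-X_1,\qquad s=V_2-V_1, \]
and restrict $\mm^2$ to $\{r>0\}$. With $\mathcal D_V=\frac12\partial_V-V$ and $\mathcal D_s=\partial_s-\frac s2$, we have
\[ V_1\partial_{X_1}+V_2\partial_{X_2}=V\partial_X+s\partial_r,\qquad\partial_{V_1}-V_1=\mathcal D_V-\mathcal D_s,\qquad\partial_{V_2}-V_2=\mathcal D_V+\mathcal D_s . \]

\step{1: the relative velocity} Add the equations for $\bY=(y,y)$ and $(y',y')$, and subtract those for $(y,y')$ and $(y',y)$. Everything cancels except the interaction between the two beads, which leaves
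\[ \mm^2\Big(\big[\partial_xU(r,0)-\partial_xU(r,y-y')\big]\,\mathcal D_sg\Big)=0 . \]
For each $r>0$, the bracket is non-zero for some $y,y'\in D$. Otherwise $\partial_xU(r,\cdot)$ would vanish, by analyticity and decay, and $U$ would be constant on $\{|q|\ge r\}$, which is impossible. A partition of unity gives $\mm^2(\mathcal D_sg)=0$ for all specular test functions supported in $\{r>0\}$.

The range of $\mathcal D_s$ on $C_c^\infty(\RR)$ consists of the functions orthogonal to $e^{-s^2/4}$. By Lemma \ref{lem:sep}, $\mm^2=e^{-s^2/4}\d s\otimes\bar\mm$ for some measure $\bar\mm$ in the remaining variables.

\step{2: the relative position} Take $g=\psi(s)G$, where $\psi\in C_c^\infty(\RR)$ is odd and $G$ is a specular test function of the remaining variables. After integration against $e^{-s^2/4}\d s$, the only surviving term of $\K_\bY g$ is $s\psi(s)\partial_rG$. Hence $\bar\mm(\partial_rG)=0$, and Lemma \ref{lem:sep} gives
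\[ \mm^2=e^{-s^2/4}\,\d s\,\d r\otimes\nn\qquad\text{on }\{r>0\}. \]
Here $\nn=\d t\,\nn_t$ is a Radon measure in the variables $(t,X,V,\omega)$. It is non-zero by Lemma \ref{lem:second}.

\step{3: deconvolution} Let $G(t,X,V,\omega)$ be a specular test function. Define a vector measure $\mu$ on $\RR\times\bar D$ by
\[ \int a\cdot\d\mu=\nn\Big(\sum_ja(q_j)\cdot\big(\nabla_{p_j}-p_j-\be\,\mathcal D_V\big)G\Big). \]
We have $\int\theta\,\d|\mu|<\infty$, since $\sum_j\theta(x_j)\jb{p_j}\le CE$. Let $\Psi$ be as in Lemma \ref{lem:deconv}, and let $x_0$ bound $X$ from above on the support of $G$.

Subtract the equations for $\bY=(y,y)$ and $(y,y')$, with $g=\psi(s)\kappa(X_2)G$, where $\psi\ge0$ and $\kappa\in C_c^\infty(x_0,\infty)$. The terms containing $\mathcal D_s$ vanish. At fixed $X$ we have $\d r=2\,\d X_2$, and the constraint $r>0$ holds on the support of $g$. As $\partial_{X_2}\sU(Q_2,\omega)=-\sum_j\be\cdot\nabla U(q_j-Q_2)$, we obtain
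\[ \int\kappa(x)\big(\Psi(x,y)-\Psi(x,y')\big)\d x=0 . \]
Thus $\nabla_y\Psi=0$ on $(x_0,\infty)\times D$. By Lemma \ref{lem:deconv}, for all $\varphi\in C_c^\infty(\RR\times D)$,
\begin{equation}\label{eq:kmsn}
\nn\Big(\sum_j\nabla\varphi(q_j)\cdot\big(\nabla_{p_j}-p_j-\be\,\mathcal D_V\big)G\Big)=0 .
\end{equation}

\step{4: transfer to $\nu_t$} Fix a smooth compactly supported function $G_1(X,V,E)\ge0$ such that $\nn_t(G_1)$ is not identically zero. Let $g_*$ be the product of $G_1$ and a bump function of $(r,s)\in(0,\infty)\times\RR$. For a specular test function $A$ on $\X$, set
\[ A'=\sum_j\nabla\varphi(q_j)\cdot(\nabla_{p_j}-p_j)A,\qquad A''=A\sum_j\partial_x\varphi(q_j). \]
Both belong to $C_c(\X)$. Apply \eqref{eq:kmsn} to $\varphi(\cdot-a\be)$ and $G=\psi(t)\,G_1\,(A\circ\tau_a)$. The term in which $\nabla_{p_j}$ acts on $G_1$ is $O(\theta(a))$, because the number and velocities of the particles near $a$ are bounded on the support of $A\circ\tau_a$. We average over $a\in[\ell,2\ell]$ and let $\ell\to\infty$. Lemma \ref{lem:far} gives
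\[ \nn_t(G_1)\,\nu_t(A')=\nn_t(\mathcal D_VG_1)\,\nu_t(A'')\qquad\text{for almost every }t. \]
By separability of $C_0(\X)$, the exceptional set can be chosen independent of $(\varphi,A)$. When $\nn_t(G_1)>0$, set $u_t=-\nn_t(\mathcal D_VG_1)/\nn_t(G_1)$. We arrive at the KMS identity
\begin{equation}\label{eq:kms}
\nu_t\Big(\sum_j\nabla\varphi(q_j)\cdot\big(\nabla_{p_j}-p_j+u_t\be\big)A\Big)=0 .
\end{equation}

\step{5: conclusion} Let $S=\sum_j\nabla\varphi(q_j)\cdot(p_j-u_t\be)$ and $S_2=\sum_j|\nabla\varphi(q_j)|^2$. In \eqref{eq:kms}, take $A=\zeta(E/K)Be^{i\xi S}$, where $B$ is a bounded smooth function of finitely many sums $\sum_j\varphi_k(q_j)$ with $\varphi_k\in C_c^\infty(\RR^3)$. As $K\to\infty$, we get $\nu_t(B(i\xi S_2-S)e^{i\xi S})=0$.

The characteristic function of $S$ given the positions therefore solves $\Phi'(\xi)=-\xi S_2\Phi(\xi)$. So $S$ is conditionally a centered Gaussian of variance $S_2$. The positions are distinct and off the wall. As $\varphi$ runs through a suitable countable family, $(\nabla\varphi(q_j))_j$ thus takes every finitely supported rational value. Hence $\nu_t$ is Maxwellian.
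\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Unbounded observables}

Let $\varphi(z)$ be smooth, affine in $p$, and zero for large $|x|$. We call \emph{local function} a function $B=G(\sum_j\varphi_0(q_j),\dots,\sum_j\varphi_k(q_j))$, where $G$ and the $\varphi_i$ are smooth with compact support, and $\varphi_0\ge0$ equals $1$ on the spatial supports of $\varphi,\varphi_1,\dots,\varphi_k$.

\begin{lemma}\label{lem:ext}
Let $(\nu_t)$ be a thermal path, and let $B$ be either $1$ or a local function. The identity $\frac{\d}{\d t}\nu_t(A)=\nu_t(\Li A)$ holds in the sense of distributions for $A=B$. It also holds for $A=B\sum_j\varphi(z_j)$, provided that $\varphi$ does not depend on $w$ at the wall, or that $\mm^1=0$.
\end{lemma}

\begin{proof}
Replace $\varphi$ by $\varphi\,\zeta(|p|^2/R)$. If $B=1$, replace it by $\zeta(\sum_j\varphi_0(q_j)/R')$. The result is bounded, and we multiply it by $\zeta(E/K)$. The identity holds for this test function: either it is specular, or $\mm^1=0$ and \eqref{eq:green} applies.

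Let first $K\to\infty$. The error is at most $CK^{-1/2}E$, by Lemma \ref{lem:E}. Let next $R'\to\infty$. The error is at most $CE\,\one_{\{\sum\varphi_0\ge R'\}}$. Finally let $R\to\infty$, by dominated convergence with the bound $CE$. This bound follows from \eqref{eq:growth}; for a local function $B$ we also use that $|\Li B|$ and $\sum_j|\varphi(z_j)|$ are at most $CE^{1/2}$ on its support, since $|\nabla\varphi_0|^2\le C\varphi_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ergodic}}

Fix $0\le\kappa\in C_c^\infty(\RR)$ with $\int\kappa=1$. We use two consequences of shift invariance, valid under any state for integrable sums. If $a$ does not depend on $x$, then $\sum_j\kappa'(x_j)a(z_j)$ has mean zero. If $a$ is invariant under simultaneous shifts, the mean of $\sum_{i\ne j}\kappa(x_j)a(z_i,z_j)$ is unchanged when $\kappa(x_j)$ is replaced by $\kappa(x_i)$.

\step{1} We show that a thermal path which is Maxwellian almost everywhere on an open interval is equal there to a fixed Gibbs state.

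For a local function $B$, we have $\nu_t(\Li B)=u_t\,\nu_t(\sum_j\partial_{x_j}B)=0$. By Lemma \ref{lem:ext}, the law of the positions is constant in time. We may assume that it is not the vacuum. For $A=\sum_j\kappa(x_j)v_j$, the two facts above and the oddness of $\nabla U$ give $\nu_t(\Li A)=0$. Hence $u_t$ is a constant $u$, and $\nu_t$ is a fixed state $\Theta$.

Now take $A=B\sum_ja(q_j)\cdot(p_j-u\be)$, with $a\in C_c^\infty(\RR\times D;\RR^3)$. Lemma \ref{lem:ext} gives $\Theta(\Li A)=0$. Integrating out the velocities, we find
\[ \Theta\Big(\sum_j\Big[a(q_j)\cdot\nabla_{q_j}B+B\,\dv a(q_j)-B\sum_{i\ne j}a(q_j)\cdot\nabla U(q_j-q_i)\Big]\Big)=0 . \]
Let $a$ be supported in an open bounded section $\Delta$. The derivation $\sum_ja(q_j)\cdot\nabla_{q_j}$ annihilates the sums $\sum_j\varphi_i(q_j)$ for which $\varphi_i$ is constant near the support of $a$. By a monotone class argument, the identity thus holds conditionally on the outside positions and on the number $k$ of particles in $\Delta$.

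Multiply the conditional law on $\Delta^k$ by the inverse of its expected Boltzmann factor. The resulting measure annihilates the divergence of $B\,(a(q_1),\dots,a(q_k))$. Near a $k$-tuple of distinct points, $B$ can be any smooth bump function and $(a(q_j))_j$ any coordinate field. The measure is therefore locally a multiple of Lebesgue measure. The set of distinct $k$-tuples is connected and has full measure, so the DLR equations hold.

\step{2} We show that if $\mm^1\ne0$, then $\nu_t$ is a Gibbs state for almost every $t\in I$.

By Proposition \ref{prop:maxwell}, the continuous function $\mm^2_t(g_*)$ is positive on some open interval, and $\nu_t$ is Maxwellian there. By Step 1, it equals a Gibbs state $\Theta$. Let $I'\subset I$ be the largest open interval containing the previous one on which $\nu_t=\Theta$ almost everywhere. Over $I'$ the measure $\mm^0$ is invariant under time translations, hence so are $\mm^1$ and $\mm^2$. Thus $\mm^2_t(g_*)$ is a positive constant on $I'$. If $I'$ had an endpoint in $I$, this function would be positive near it, and Proposition \ref{prop:maxwell} and Step 1 would extend $I'$. So $I'=I$.

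\step{3} Suppose now that $\mm^1=0$. Lemma \ref{lem:ext} applies to $A=\sum_j\kappa(x_j)\,y_j\cdot w_j$. Set $A_0=\sum_j\kappa(x_j)|w_j|^2$. Since $U$ is repulsive,
\[ \nu_t(\Li A)=\nu_t(A_0)-\frac12\,\nu_t\Big(\sum_{i\ne j}\kappa(x_j)\,(y_j-y_i)\cdot\nabla_yU(q_j-q_i)\Big)\ge\nu_t(A_0). \]
Combining this with Step 2, \emph{every} thermal path satisfies, for $0\le\psi\in C_c^\infty(I)$,
\[ \int_I\psi\,\one_{\{\nu_t\text{ is not Gibbs}\}}\,\nu_t(A_0)\,\d t\le\int_I|\psi'|\,\nu_t(|A|)\,\d t . \]
We average over the random path of Proposition \ref{prop:paths}, choosing $\psi$ with $\int\psi\ge T/2$ and $\int|\psi'|=2$. This yields
\[ \int\one_{\{\Theta\text{ is not Gibbs}\}}\,\Theta(A_0)\,\QQ(\d\Theta)\le\frac4T\,\nu(|A|). \]
As $T$ is arbitrary, the left side vanishes. By Lemma \ref{lem:tight}, almost surely no particle has $w_j=0$. So, for $\QQ$-almost every $\Theta$, $\Theta(A_0)=0$ forces $\Theta$ to be the vacuum, which is a Gibbs state. Hence $\QQ$ is carried by Gibbs states. \qed

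\subsection{Proof of Theorem \ref{thm:euler}}

Time is now macroscopic. We consider the modulated free energy
\[ \mathcal H_L(t)=\frac1L\mathcal F(F_{Lt})-\frac1L\,F_{Lt}\Big(\sum_j\big[\lambda(t,x_j/L)+u(t,x_j/L)v_j\big]\Big)+\int_0^1P(\rho(t,x))\,\d x . \]
Let $\Phi$ be a function of $(t,x)$ and of the averages $\hat\rho,\hat m,\hat e,\hat\Pi$ over a section of length $\ell$. We write
\[ [\Phi]_t=\frac1L\int_0^L\EE\,\Phi(t,a/L,\tau_a\omega_{Lt})\,\d a. \]
In the estimates below it is convenient to start this integral at $a=-\ell$, with the coefficients frozen at $x=0$ for $a<0$. Every particle is then counted with the same weight. The symbol $o(1)$ denotes a quantity which vanishes, uniformly in $t\le t_*$, as $L\to\infty$ and then $\ell\to\infty$.

\step{1: initial time} We have $\mathcal H_L(0)=L^{-1}\Ent(F_0|\mu_{\rm loc})-L^{-1}\log Z_{\rm loc}+\int P(\rho(0,\cdot))$, where
\[ Z_{\rm loc}=\frac1{N!}\int\exp\Big(\sum_jf'(\rho(0,x_j/L))-\sum_{i<j}U(q_i-q_j)\Big)\d q . \]
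As in \eqref{eq:glue}, place the particles in separated sections of small macroscopic length, in numbers prescribed by $\rho(0,\cdot)$. Lemma \ref{lem:free} gives $\liminf L^{-1}\log Z_{\rm loc}\ge\int(\rho f'(\rho)-f(\rho))(0,\cdot)$. Hence $\limsup\mathcal H_L(0)\le0$.

In particular $\mathcal F(F_0)\le CL+\frac14F_0(H)$, where $F_0(H)<\infty$ by the entropy inequality. Since $\frac12F_0(H)\le\mathcal F(F_0)+CL$ by \eqref{eq:block}, we get $\Ent(F_0|\mu_{\rm eq})\le CL$. So Theorem \ref{thm:ergodic} applies with $T_L=Lt_*$, and $\mathcal H_L$ is uniformly bounded. It suffices to argue along a subsequence for which $\nu^L$ converges to some $\nu$.

\step{2: coercivity} Let
\[ \mathsf d^2=(\hat\rho-\rho)^2+(\hat m-\rho u)^2,\qquad\Xi=c\,\mathsf d^2\,\one_{\{\hat e\le K\}}+\tfrac14\hat e\,\one_{\{\hat e>K\}} . \]
We claim that, for a large $K\ge1$ and a small $c>0$,
\begin{equation}\label{eq:coercive}
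[\Xi]_t\le\mathcal H_L(t)+o(1).
\end{equation}
Apply \eqref{eq:block} with $\Psi=\ell(\lambda\hat\rho+u\hat m-P(\rho)+\Xi)$ in each section, and average over the position of the partition. Freezing $\lambda$ and $u$ on each section costs $O(\ell/L)$, by the energy bound. It remains to check that $\varpi_\ell(e^{\Psi-H})\le e^{o(\ell)}$, uniformly over the compact range of $(\rho,u)$.

On $\{\hat e>K\}$ we have $\Xi\le\hat e/2-K/4$. This set therefore contributes at most $e^{(C-K/4)\ell}$, which is at most $1$ for large $K$.

On $\{\hat e\le K\}$, the number $k=\ell\hat\rho$ of particles is at most $K\ell$. We have
\[ \ell(\lambda\hat\rho+u\hat m)-H=kf'(\rho)-\frac12\sum_j|p_j-u\be|^2-\sum_{i<j}U(q_i-q_j) \]
and $\mathsf d^2\le C(\hat\rho-\rho)^2+2(\hat m-\hat\rho u)^2$. Under the Gaussian weight, $\ell(\hat m-\hat\rho u)$ is centered with variance $k$. If $c\le1/(8K)$, the factor $\exp(2c\ell(\hat m-\hat\rho u)^2)$ thus has mean at most $2$. By Lemma \ref{lem:free}, the contribution of each $k$ is at most
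\[ 2\exp\Big(-\ell\big[f(\hat\rho)-f(\rho)-f'(\rho)(\hat\rho-\rho)-Cc(\hat\rho-\rho)^2\big]+o(\ell)\Big). \]
The function $f$ is convex, and uniformly convex near the range of $\rho$. For small $c$, the bracket is therefore non-negative on $\{\hat\rho\le K\}$. This proves \eqref{eq:coercive}.

\step{3: evolution} The sum in $\mathcal H_L$ does not jump at collisions, because the lateral wall preserves $v_j$ and $u$ vanishes at the ends. From \eqref{eq:euler} and $P'=\rho f''$, we compute
\[ \partial_t\lambda=(u^2-P'(\rho))\partial_xu,\qquad\partial_x\lambda+\partial_tu=-2u\,\partial_xu,\qquad\frac{\d}{\d t}\int P(\rho)=\int\big(P(\rho)-\rho P'(\rho)\big)\partial_xu . \]
The derivative of the sum with respect to $t$ is hence
\[ \sum_j\partial_xu\,\big[(v_j-u)^2-P'(\rho)\big]-L\sum_{i<j}\big(u(t,x_i/L)-u(t,x_j/L)\big)\,\partial_xU(q_i-q_j), \]
the coefficients of the first sum being evaluated at $(t,x_j/L)$. We expand $u$ to first order and replace the sums by averages over sections. A pair is then counted with weight $(1-|x_i-x_j|/\ell)_+$. By \eqref{eq:super}, the total error is at most $C(\ell/L+1/\ell)(N+H)$. Since $\mathcal F(F_{Lt})$ is non-increasing,
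\begin{equation}\label{eq:evolution}
\mathcal H_L(t)\le\mathcal H_L(0)-\int_0^t[\partial_xu\,\mathcal R]_s\,\d s+o(1),
\end{equation}
where $\mathcal R=\hat\Pi-2u\hat m+u^2\hat\rho-P(\rho)-P'(\rho)(\hat\rho-\rho)$.

\step{4: local equilibrium} Replace the four averages by their limits under an ergodic Gibbs state. If $\hat\rho>0$, Lemma \ref{lem:virial} gives
\[ \mathcal R=\frac{(\hat m-\hat\rho u)^2}{\hat\rho}+P(\hat\rho)-P(\rho)-P'(\rho)(\hat\rho-\rho), \]
which is $O(\mathsf d^2)$ for small $\mathsf d$. In all cases $|\mathcal R|\le C(1+\hat e)$. So there is $C_1$ such that $|\mathcal R|\le C_1\mathsf d^2$ for every ergodic Gibbs state with $\hat e\le2K$.

Returning to finite $\ell$, let
\[ \Delta_\ell=\zeta(\hat e/K)\,\sup\big(|\mathcal R|-C_1\mathsf d^2\big)_+ , \]
the supremum being over the range of $(\rho,u)$. This is a bounded function of the configuration, continuous $\nu$-almost everywhere. Hence $\nu^L(\Delta_\ell)\to\nu(\Delta_\ell)$. By Theorem \ref{thm:ergodic} and the ergodic theorem, $\nu(\Delta_\ell)\to0$ as $\ell\to\infty$. Thus $\int_0^{t_*}[\Delta_\ell]_s\,\d s=o(1)$.

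\step{5: conclusion} We have $|\mathcal R|\le C\,\Xi+\Delta_\ell$. By \eqref{eq:coercive}, \eqref{eq:evolution} and Step 4, the bounded non-negative function $\bar{\mathcal H}=\limsup_L\mathcal H_L$ satisfies $\bar{\mathcal H}(t)\le C\int_0^t\bar{\mathcal H}(s)\,\d s$. Gronwall's lemma gives $\bar{\mathcal H}=0$. By \eqref{eq:coercive}, $[\Xi]_t$, and therefore $[\mathsf d]_t$, tends to zero for every $t$, as $L\to\infty$ and then $\ell\to\infty$. Since the function $\varphi$ of the statement is uniformly continuous, the theorem follows. \qed

\end{document}
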